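\documentclass[oneside,english,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Absence of macroscopic loops above loop weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A uniform graph homomorphism from $\Z^2$ to $\Z$ has level lines at every scale, and each line can be oriented in two ways. It is predicted that such behavior is impossible when each loop carries a weight $n>2$. We prove that in periodic limits of mirror-symmetric planar loop models with $n>2$, only $O(\sqrt{\log r})$ loops separate two points at distance $r$. The proof uses neither exact solvability nor a small parameter. It follows that the random-cluster model with any $q>4$, and hence the Potts model with $q\ge5$, has a discontinuous phase transition on every planar lattice with the symmetries of $\Z^2$. We also obtain results for the loop $O(n)$ model with any $n>2$, and for uniform homomorphisms from $\Z^2$ to regular trees.
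\end{abstract}
\maketitle

\section{Introduction}

This paper concerns planar random surfaces and the loops formed by their level lines. The basic example is a uniformly chosen graph homomorphism from a domain in $\Z^2$ to $\Z$. Chandgotia, Peled, Sheffield and Tassy~\cite{CPST} proved that it delocalizes. Its variance is logarithmic~\cite{DHLRR}, which reflects the presence of level lines at every scale, and in the plane it converges to the Gaussian free field~\cite{OAI} (see~\cite{DKLM} for a different range of the six-vertex model). Among the questions of~\cite{CPST} is what happens when $\Z$ is replaced by another target, there taken to be $\Z^m$.

On crossing a level line the height moves to one of its two neighbors in $\Z$. If the target is a regular tree of degree $n$ there are $n$ choices, so each line carries the weight $n$. One is thus led to \emph{loop models}, in which $n$ is a real parameter. The best known are the loop $O(n)$ model and the loop representation of the random-cluster model, where $n=\sqrt q$. Following Baxter~\cite{Bax} and Nienhuis~\cite{Nie}, it is predicted that $n=2$ is a universal threshold: loops at every scale can occur for $n\le2$ but never for $n>2$, whatever the lattice and the local weights. For the Potts model this says that the phase transition is discontinuous on every planar lattice once $q>4$.

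Macroscopic loops are known to occur in many cases with $n\le 2$~\cite{DST,DGPS,GL}. To our knowledge, their absence for $n>2$ has been established only in solvable or perturbative situations.
\begin{itemize}
\item For the random-cluster model on $\Z^2$ with $q>4$, discontinuity was proved by the Bethe ansatz~\cite{DGHMT} and again, by a short argument, in~\cite{RS}. Both proofs use the correspondence~\cite{BKW} between the self-dual model and the six-vertex model. The star-triangle transformation extends the result to isoradial graphs with their special weights~\cite{DLM}.
\item Contour methods give discontinuity when $q$ is large~\cite{KS,LMMRS}.
\item In the loop $O(n)$ model, loops are exponentially small for large $n$ and all edge weights $x$~\cite{DPSS}, and for $n>1$ and small $x$~\cite{Tag}, up to $x<1/\sqrt3+\eps(n)$~\cite{GM}. See~\cite{PS} for a survey.
\end{itemize}
We give an argument which applies to every $n>2$ and needs only mirror symmetry.

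\subsection{Notation}
The letters $c,C$ denote positive constants depending only on the parameters of the model. Given a family of disjoint loops in the plane and two points $v,w$, let
\[
N(v,w):=\text{the number of loops which surround $v$ but not $w$}.
\]

\subsubsection{The random-cluster model}
A \emph{square-symmetric lattice} is a connected, locally finite graph $\G$, embedded in the plane with piecewise linear edges, which is invariant under translations by $\Z^2$, rotation by $\pi/2$ about the origin and reflection in the coordinate axes. Examples include the Union Jack and square-octagon lattices. On a finite subgraph $(V,E)$, the free random-cluster measure gives $\omega\subset E$ a probability proportional to
\[
p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{k(\omega)},
\]
where $k(\omega)$ is the number of clusters of $(V,\omega)$. For $q\ge1$ we write $\phi^0$ and $\phi^1$ for the free and wired infinite-volume measures and $p_c$ for the critical point. Set $\Lambda_r:=[-r,r]^2$.

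\subsubsection{The loop $O(n)$ model}
Let $\T$ be the triangular lattice formed by the centers of the faces of the hexagonal lattice. Consider the faces within graph distance $r$ of the origin in $\T$. The measure $\P_r$ gives each family $\omega$ of disjoint cycles made of edges of these faces a probability proportional to $x^{\#\text{edges}}\,n^{\#\text{loops}}$.

\subsubsection{Homomorphisms into trees}
Let $T_\Delta$ be the $\Delta$-regular tree with root $o$, and let $|a|$ be the distance from $o$ to $a$. For odd $L$, let $f_L$ be a uniformly chosen graph homomorphism from $\{v\in\Z^2\colon\|v\|_1\le L+1\}$ to $T_\Delta$ which equals $o$ on $\{\|v\|_1=L+1\}$. The case $\Delta=2$ is the model of~\cite{CPST}; for tree targets see also~\cite{MT}.

\subsection{Results}
Our main result is the universality of the first-order transition.

\begin{thm}\label{thm:potts}
Let $\G$ be a square-symmetric lattice and $q>4$. The phase transition of the random-cluster model on $\G$ is discontinuous: at $p=p_c$, for each vertex $v$ and all large $r$,
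\[
\phi^1(v\leftrightarrow\infty)>0\qquad\text{and}\qquad\phi^0(v\leftrightarrow\Lambda_r^c)\le e^{-cr}.\]
In particular, the $q$-state Potts model on $\G$ has positive spontaneous magnetization at its critical temperature for every integer $q\ge5$.
\end{thm}

The condition $q>4$ is optimal, as the transition on $\Z^2$ is continuous for $1\le q\le4$~\cite{DST}. The next theorem covers every edge weight of the loop $O(n)$ model.

\begin{thm}\label{thm:loop}
Let $n>2$ and $x>0$.
\begin{enumerate}
\item[(i)] Let $\P$ be a subsequential limit of $(\P_r)$ which has no infinite paths and is invariant under translations by $m\T$ for some integer $m\ge1$. Then
\[
\E N(0,v)\le C\sqrt{\log|v|}\qquad\text{for all $v\in m\T$ with $|v|\ge2$}.
\]
\item[(ii)] If $x\le1/\sqrt n$ then $\P_r$ converges, and in the limit the probability that the origin is surrounded by a loop of diameter at least $k$ is at most $e^{-ck}$.
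\end{enumerate}
\end{thm}

By (i), the fraction of the first $J$ dyadic annuli which contain a loop around the origin has expectation $O(J^{-1/2})$. In a critical phase it would be bounded below. Part (ii) is new for $2<n<3$, and it fails at $(n,x)=(2,1/\sqrt2)$~\cite{DGPS}. Lastly, we return to homomorphisms.

\begin{thm}\label{thm:tree}
For $\Delta\ge3$ and odd $L\ge3$,
\[
\E|f_L(0)|\le C\sqrt{\log L}\qquad\text{and}\qquad\P(|f_L(0)|\le2)\ge\frac c{\log L}.
\]
\end{thm}

Some comments are in order.

Theorem~\ref{thm:potts} is the full predicted statement for its class of lattices. Theorems~\ref{thm:loop}(i) and~\ref{thm:tree} fall short of the predictions, which are exponential decay for every $x$ and bounded $\E|f_L(0)|$. Also, when $x>1/\sqrt n$ we do not prove that a limit as in Theorem~\ref{thm:loop}(i) exists.

The idea is simplest for trees. Each level line around a point makes the value there take one step of a random walk on $T_\Delta$. For $\Delta\ge3$ this walk has positive speed, so level lines at every scale would force $|f_L(0)|$ to be of order $\log L$. On the other hand, reflection positivity bounds the fluctuations of \emph{every} Lipschitz function of the field, with values in a Hilbert space, by $\sqrt{\log L}$. Trees embed in Hilbert space well enough to make these two statements incompatible. This use of embeddings is borrowed from Bourgain~\cite{Bou} and from the theory of Markov type~\cite{NPSS}.

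For non-integer $n$ there is no regular tree. In its place we use an infinite-dimensional representation of Woronowicz's quantum group~\cite{Wor}, acting on the Temperley--Lieb representation of the loops~\cite{TL,BKW}. Operators attached to strings in this way are familiar from~\cite{BF}. The new point is that this particular representation gives reflection positive functions of the loop counts which vary slowly at first and then drop to zero. Our infrared bound, in the spirit of~\cite{FSS}, rests on the spectral representation in coordinate and diagonal directions used in~\cite{ADC}. Spectral representations are also central to~\cite{DKLM}. The only substantial results which we quote are the dichotomy theorems of~\cite{DT} and~\cite{DGPS}, stated in Section~\ref{sec:nocrit}.

\section{No critical phase}\label{sec:nocrit}

Theorems~\ref{thm:potts} and~\ref{thm:loop} follow from one general statement, which is proved in Sections~\ref{sec:tools} and~\ref{sec:count}.

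Let $\Gamma$ be a square or triangular lattice containing the origin. Its \emph{mirrors} are the following lines through the origin: the two axes and the two diagonals in the square case, and the three lines through nearest neighbors in the triangular case. For a given mirror, $\theta$ denotes the reflection in it and $\Gamma^+$ the part of $\Gamma$ in one of the closed half-planes which it bounds.

A \emph{loop model of weight $n$} is a probability measure on a finite set of configurations. Each configuration $\omega$ is a finite family of disjoint simple closed curves avoiding $\Gamma$, and has probability proportional to $n^{\#\text{loops}}W(\omega)$ for a function $W\ge0$. The model \emph{factorizes} across a mirror if the configurations split into classes of the form
\[
\{\omega_1\cup\theta\omega_2\colon\omega_1,\omega_2\in\Omega_\tau\},\qquad\text{with}\quad W(\omega_1\cup\theta\omega_2)=W_\tau(\omega_1)W_\tau(\omega_2).
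\]
Here $\Omega_\tau$ is a set of systems of disjoint loops and arcs in the half-plane. They meet the mirror only at the endpoints of the arcs, and these endpoints are the same for all members of $\Omega_\tau$.

\begin{thm}\label{thm:general}
Let $n>2$. Consider a sequence of loop models of weight $n$ which factorize across all mirrors of $\Gamma$. Suppose that
\begin{enumerate}
\item for all $v,w\in\Gamma$ the pair $(N(v,w),N(w,v))$ converges in distribution, to a limit depending only on $w-v$;
\item $N(0,e)+N(e,0)\le B$ for some constant $B$ and all nearest neighbors $e$ of the origin.
\end{enumerate}
Then the limiting distribution satisfies, for $v\in\Gamma$ with $|v|\ge2$ and $t>0$,
\[
\P(N(0,v)\ge t)\le\frac{C\log|v|}{t^2}.
\]
Consequently $\E N(0,v)\le C\sqrt{\log|v|}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
Duminil-Copin and Tassion~\cite{DT} proved that for $q\ge1$, on a planar lattice with these symmetries, one of the following holds at $p_c$.
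\begin{itemize}
\item The transition is discontinuous, in the sense of Theorem~\ref{thm:potts}.
\item For each $\rho>0$, the probability of crossing a $\rho r\times r$ rectangle is bounded away from $0$ and $1$, uniformly in large $r$ and in the boundary conditions imposed at distance $r$ from the rectangle.
\end{itemize}
Assume the second alternative. By the FKG inequality, whatever the configuration outside $\Lambda_{8r}\setminus\Lambda_r$, this annulus contains an open circuit around the origin with probability at least $c$. The same holds for a dual circuit. In particular, all clusters are finite under $\phi^0$.

Draw a small disc around each vertex and a much thinner ribbon along each open edge, respecting the symmetries of $\G$. The \emph{loops} of $\omega$ are the boundary components of the union of these discs and ribbons. On a finite graph $(V,E)$ there is one loop for each cluster and one for each bounded face of $(V,\omega)$. By Euler's formula their number is $2k(\omega)+|\omega|-|V|$. Thus the free measure on the subgraph induced by the vertices in $\Lambda_r$ is a loop model of weight $n=\sqrt q>2$, with
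\[
W(\omega)=\Big(\frac p{(1-p)\sqrt q}\Big)^{|\omega|}.
\]
It factorizes across the mirrors of $\Gamma=\Z^2$: let $\tau$ record the states of the edges which lie in the mirror or cross it.

These measures converge to $\phi^0$, which is invariant under $\Z^2$. A loop separating $v$ from $w$ crosses the segment between them and bounds a cluster near that segment. As clusters are finite, hypothesis (1) of Theorem~\ref{thm:general} follows. Hypothesis (2) holds by local finiteness. Hence $\E N(0,v)\le C\sqrt{\log|v|}$ under $\phi^0$.

However, there are at least $c\log|v|$ disjoint pairs of consecutive annuli as above which separate $0$ from $v$. In each pair, with probability at least $c^2$, the inner annulus contains an open circuit and the outer one a dual circuit. A loop surrounding the origin then lies between the two circuits. So $\E N(0,v)\ge c\log|v|$ for large $|v|$, a contradiction.
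\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Take $\Gamma=m\T$. Each mirror avoids the vertices of the hexagonal lattice and crosses edges at their midpoints. The measure $\P_r$ factorizes across it, with $\tau$ the set of crossing edges which are used. Hypothesis (2) holds with $B=m$. The loops separating $v$ from $w$ pass through a fixed finite set of edges, and under $\P$ all paths through these edges close up. This gives hypothesis (1) and proves (i).

For $n\ge1$ and $x\le1/\sqrt n$, Duminil-Copin, Glazman, Peled and Spinka~\cite{DGPS} proved that $\P_r$ converges to a translation-invariant Gibbs measure without infinite paths, and that one of the following holds.
\begin{itemize}
\item The bound in (ii).
\item For all large $k$ and all boundary conditions, the annulus of radii $k$ and $2k$ contains a loop around the origin with probability at least $c$.
\end{itemize}
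The second alternative gives $\E N(0,v)\ge c\log|v|$ for large $|v|$, which contradicts (i).
\end{proof}

\section{Tools}\label{sec:tools}

\subsection{An infrared bound}
Call a bounded function $G\colon\Gamma\to\R$ \emph{reflection positive} if $G(-v)=G(v)$ and, for every mirror, $G\circ\theta=G$ and the matrix $(G(v-\theta w))_{v,w\in\Gamma^+}$ is positive semidefinite.

\begin{lemma}\label{lem:IR}
Let $\Gamma$ have unit spacing and let $G$ be reflection positive. Put $D:=\max_e(G(0)-G(e))$, the maximum being over the nearest neighbors of the origin. Then, with $C$ an absolute constant,
\[
G(0)-G(v)\le CD\log|v|\qquad\text{for }|v|\ge2.
\]
\end{lemma}

\begin{proof}
\emph{Reduction to summable $G$.} For $0<z<1$ let $g_z(v):=\sum_jz^j\,\P(X_j=v)$, where $X$ is simple random walk on $\Gamma$ started at the origin. The walk cannot cross a mirror without visiting it. Decomposing at the first and last visits gives
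\[
g_z(v-\theta w)=\sum_{y,y'}H(v,y)\,g_z(y-y')\,H(w,y'),
\]
where $y,y'$ run over the mirror and $H$ is the discounted hitting kernel. As $g_z$ is positive definite, it is reflection positive. By the Schur product theorem, so is the summable function $G\,g_z/g_z(0)$. By recurrence this function tends to $G$ pointwise as $z\uparrow1$. We may therefore assume that $G$ is summable. Let $\hat G(k):=\sum_vG(v)e^{ik\cdot v}$.

\emph{Spectral representation.} Fix a mirror with unit tangent $\sigma$ and unit normal $\nu$. The lattice is a union of rows parallel to the mirror, with spacing $a\le1$. For $\kappa\in\R$ and $j\in\Z$ set
\[
c_j:=\sum_{v\text{ in row }j}G(v)e^{i\kappa v\cdot\sigma},
\]
so that $c_{-j}=c_j$. Test positivity on the function equal to $b_je^{i\kappa v\cdot\sigma}$ on a long segment of row $j$, for finitely many $j\ge0$, and divide by the length. In the limit, $\sum_{j,l\ge0}b_j\overline{b_l}\,c_{j+l}\ge0$. Since $(c_j)$ is summable, Hamburger's theorem gives $c_j=\int\lambda^{|j|}\,d\rho_\kappa(\lambda)$ for a positive measure $\rho_\kappa$ on $(-1,1)$. Hence
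\[
\hat G\Big(\kappa\sigma+\frac pa\nu\Big)=\int P_\lambda(p)\,d\rho_\kappa(\lambda),\qquad P_\lambda(p):=\frac{1-\lambda^2}{1-2\lambda\cos p+\lambda^2}.
\]
In particular $\hat G\ge0$. The denominator equals both $(1-\lambda)^2+4\lambda\sin^2\frac p2$ and $(1+\lambda)^2-4\lambda\cos^2\frac p2$. So on $[0,\pi]$ the function $\sin^2(p/2)P_\lambda(p)$ increases and the function $\cos^2(p/2)P_\lambda(p)$ decreases. It follows that if $k-k'$ is parallel to $\nu$ and $0<|k\cdot\nu|\le|k'\cdot\nu|\le\pi/2$, then
\begin{equation}\label{eq:line}
\Big(\frac{k\cdot\nu}{k'\cdot\nu}\Big)^2\hat G(k)\le\hat G(k')\le2\hat G(k).
\end{equation}

\emph{A Harnack inequality.} Let $0<|k|\le1$. At least two of the mirrors make an angle of $\pi/8$ or more with $k$. Any $k'$ with $|k'-k|\le\delta|k|$ is reached from $k$ by a move normal to the first of these and a move normal to the second, each of length at most $C\delta|k|$. If $\delta$ is a small absolute constant, then in each move the normal component changes by a factor of at most $2$ and stays below $\pi/2$. So~\eqref{eq:line} gives $\hat G(k')\le16\hat G(k)$. Chaining these estimates, for every $r\le1$ all values of $\hat G$ on $\{r/2\le|k|\le r\}$ are within an absolute factor of each other.

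\emph{Conclusion.} Let $\mathcal B$ be the Brillouin zone of $\Gamma$, which contains the unit disc. On $\mathcal B$ we have $\sum_e(1-\cos k\cdot e)\ge c|k|^2$, so
\begin{equation}\label{eq:energy}
\int_{\mathcal B}|k|^2\hat G(k)\,dk\le CD.
\end{equation}
Let $0<|k|=r\le1$. The Harnack inequality, \eqref{eq:line} and~\eqref{eq:energy} give
\[
\hat G(k)\le C\hat G(r\nu)\le Cr^{-2}\hat G(\nu)\le Cr^{-2}\int_{1/2\le|k'|\le1}\hat G(k')\,dk'\le CDr^{-2}.
\]
Insert this in $G(0)-G(v)=|\mathcal B|^{-1}\int_{\mathcal B}(1-\cos k\cdot v)\hat G(k)\,dk$. The region $|k|\le1$ contributes at most $CD\log|v|$, and by~\eqref{eq:energy} the rest contributes at most $CD$.
\end{proof}

\subsection{Link patterns (following Temperley--Lieb)}
From now on write $n=s+s^{-1}$ with $0<s<1$. All Hilbert spaces below are real. Let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\R^2$ and put
\[
\chi:=s^{1/2}\,\mathbf e_1\otimes\mathbf e_2+s^{-1/2}\,\mathbf e_2\otimes\mathbf e_1.
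\]
A \emph{link pattern} is a non-crossing pairing $\pi$ of the points $1,\dots,2m$ on a line. Let $\chi_\pi\in(\R^2)^{\otimes2m}$ be the product of one copy of $\chi$ for each pair, with the first factor placed at the left point of the pair.

We have $\|\chi\|^2=n$, and the coefficient matrix of $\chi$ squares to the identity. This gives the following \emph{contraction rule}. Contract $\chi_\pi$ with $\chi$ in the factors $k,k+1$.
\begin{itemize}
\item If $\{k,k+1\}\in\pi$, the result is $n\chi_{\tilde\pi}$, where $\tilde\pi$ is $\pi$ with this pair deleted.
\item Otherwise it is $\chi_{\tilde\pi}$, where $\tilde\pi$ deletes $k,k+1$ and pairs their former partners.
\end{itemize}
Drawing $\pi$ above the line and $\pi'$ below it produces a number $\ell(\pi,\pi')$ of loops. Repeated contraction shows that
\begin{equation}\label{eq:gram}
\langle\chi_{\pi'},\chi_\pi\rangle=n^{\ell(\pi,\pi')}.
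\end{equation}

\subsection{A string operator}
Let $\mathcal H:=\ell^2(\{0,1,2,\dots\})$, with basis $(\delta_k)$, and define
\[
\alpha\delta_k:=\sqrt{1-s^{2k}}\,\delta_{k-1}\quad(\text{so }\alpha\delta_0=0),\qquad\gamma\delta_k:=(-s)^k\delta_k.
\]
These operators form the standard representation of the quantum group of~\cite{Wor} with parameter $-s$. All we need are the relations
\begin{equation}\label{eq:relations}
\alpha^*\alpha+\gamma^2=1,\qquad\alpha\alpha^*+s^2\gamma^2=1,\qquad\alpha\gamma+s\gamma\alpha=0,\qquad\gamma\alpha^*+s\alpha^*\gamma=0,
\end{equation}
which are immediate from the definitions. Set
\[
U:=\begin{pmatrix}\alpha&s\gamma\\\gamma&\alpha^*\end{pmatrix}\text{ on }\R^2\otimes\mathcal H,\qquad M:=\frac{s^{-1}\alpha+s\alpha^*}n\text{ on }\mathcal H.
\]
Then $\|M\|\le1$. On $(\R^2)^{\otimes2m}\otimes\mathcal H$, let $U_k$ denote $U$ acting on the $k$th factor and on $\mathcal H$.

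\begin{lemma}\label{lem:U}
The operator $U$ is unitary. For $\eta,\eta'\in\mathcal H$,
\begin{gather}
U_2U_1(\chi\otimes\eta)=\chi\otimes\eta,\label{eq:cup}\\
\langle\chi\otimes\eta',U_2(\chi\otimes\eta)\rangle=n\langle\eta',M\eta\rangle,\qquad\langle\chi\otimes\eta',U_1(\chi\otimes\eta)\rangle=n\langle M\eta',\eta\rangle.\label{eq:trace}
\end{gather}
\end{lemma}

\begin{proof}
The equations $U^*U=UU^*=1$ are exactly~\eqref{eq:relations}. Writing $U_{ab}$ for the entries of $U$, the $\mathbf e_a\otimes\mathbf e_b$ component of the left side of~\eqref{eq:cup} is $(s^{1/2}U_{b2}U_{a1}+s^{-1/2}U_{b1}U_{a2})\eta$. For $(a,b)=(1,2),(2,1),(1,1),(2,2)$ the operator in parentheses is, respectively,
\[
s^{1/2}(\alpha^*\alpha+\gamma^2),\quad s^{-1/2}(s^2\gamma^2+\alpha\alpha^*),\quad s^{1/2}(s\gamma\alpha+\alpha\gamma),\quad s^{-1/2}(s\alpha^*\gamma+\gamma\alpha^*).
\]
These equal $s^{1/2},s^{-1/2},0,0$, as required. The two contractions in~\eqref{eq:trace} give $sU_{22}+s^{-1}U_{11}=nM$ and $sU_{11}+s^{-1}U_{22}=nM^*$.
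\end{proof}

The points $1,\dots,2m$ cut the line into \emph{gaps} $0,\dots,2m$, with gap $p$ lying between the points $p$ and $p+1$. Define
\[
S_p:=U_{2m}U_{2m-1}\cdots U_{p+1},\qquad S_{2m}:=1.
\]
One may picture $S_p$ as a string running from gap $p$ to $+\infty$. The next lemma says that two such strings count the loops which separate their endpoints.

\begin{lemma}\label{lem:string}
Draw $\pi$ above the line and $\pi'$ below it. Suppose that $i$ of the resulting loops surround gap $p$ but not gap $p'$, and that $j$ of them surround gap $p'$ but not gap $p$. Then for $\eta,\eta'\in\mathcal H$,
\[
\big\langle S_{p'}(\chi_{\pi'}\otimes\eta'),\,S_p(\chi_\pi\otimes\eta)\big\rangle=n^{\ell(\pi,\pi')}\langle M^j\eta',M^i\eta\rangle.
\]
\end{lemma}

\begin{proof}
We use induction on $m$. By symmetry assume $p\le p'$. As $S_{p'}$ is unitary, the left side equals
\begin{equation}\label{eq:segment}
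\big\langle\chi_{\pi'}\otimes\eta',\,U_{p'}\cdots U_{p+1}(\chi_\pi\otimes\eta)\big\rangle.
\end{equation}
If $p=p'$, which includes the case $m=0$, the claim is~\eqref{eq:gram}. Let $p<p'$. Call a pair $\{k,k+1\}$ a \emph{short arc at gap $k$}.

\emph{Case 1: one of the patterns has a short arc at a gap $k\notin\{p,p'\}$.} Then $U_k$ and $U_{k+1}$ either both appear in~\eqref{eq:segment} or both do not. If they appear, they can be deleted. For an arc of $\pi$ this is~\eqref{eq:cup}, and for an arc of $\pi'$ it is~\eqref{eq:cup} combined with unitarity. Now apply the contraction rule in the factors $k,k+1$. It either erases a loop which surrounds only gap $k$ and produces a factor $n$, or pushes the short arc across the line. Neither operation changes $i$ or $j$, and the induction hypothesis applies.

\emph{Case 2: both patterns have a short arc at gap $p$, or both have one at gap $p'$.} In the first situation the two arcs form a loop which surrounds $p$ but not $p'$. Of its two points only the right one, $p+1$, is acted on in~\eqref{eq:segment}, and $U_{p+1}$ acts first. By~\eqref{eq:trace}, erasing this loop replaces $\eta$ by $nM\eta$, and it lowers $i$ by one. In the second situation only the left point $p'$ is acted on, and $U_{p'}$ acts last. Erasing the loop replaces $\eta'$ by $nM\eta'$ and lowers $j$ by one. Again the induction hypothesis applies.

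These cases are exhaustive. Indeed, every pattern has a short arc. If neither case occurs, then one pattern has its only short arc at $p$ and the other has its only short arc at $p'$. A pattern with a single short arc consists of $m$ nested arcs, and its short arc is at gap $m$. This would give $p=p'=m$.
\end{proof}

\section{Counting loops}\label{sec:count}

We now prove Theorem~\ref{thm:general}. For a unit vector $\xi\in\mathcal H$ define
\[
\kappa_\xi(i,j):=\langle M^j\xi,M^i\xi\rangle,\qquad i,j\ge0.
\]
This function is symmetric, is bounded by $1$ in absolute value, and satisfies $\kappa_\xi(0,0)=1$.

\begin{lemma}\label{lem:RP}
Suppose that a loop model of weight $n$ factorizes across a mirror. Then the matrix
\[
\Big(\E\,\kappa_\xi\big(N(v,\theta w),N(\theta w,v)\big)\Big)_{v,w\in\Gamma^+}
\]
is positive semidefinite.
\end{lemma}

\begin{proof}
Fix a class $\tau$, with $2m$ endpoints on the mirror. For $\omega\in\Omega_\tau$, let $\pi(\omega)$ be the link pattern formed by its arcs and $\ell(\omega)$ the number of its closed loops. For $v\in\Gamma^+$, let $r(\omega,v)$ be the number of these closed loops which surround $v$. Choose a gap $p(\omega,v)$ which can be joined to $v$ within the half-plane without meeting an arc. Define
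\[
\Psi(\omega,v):=n^{\ell(\omega)}\,S_{p(\omega,v)}\big(\chi_{\pi(\omega)}\otimes M^{r(\omega,v)}\xi\big).
\]

Consider the configuration $\omega_1\cup\theta\omega_2$ and the points $v$ and $\theta w$. A loop which crosses the mirror surrounds $v$ exactly when it surrounds the gap $p(\omega_1,v)$. It surrounds $\theta w$ exactly when it surrounds the gap $p(\omega_2,w)$. A closed loop of $\omega_1$ cannot surround $\theta w$, and a closed loop of $\theta\omega_2$ cannot surround $v$. Lemma~\ref{lem:string} therefore gives
\[
\langle\Psi(\omega_2,w),\Psi(\omega_1,v)\rangle=n^{\#\text{loops}}\,\kappa_\xi\big(N(v,\theta w),N(\theta w,v)\big).
\]
Let $Z$ be the partition function. For finitely supported real $(b_v)$ we obtain
\[
\sum_{v,w}b_vb_w\,\E\,\kappa_\xi\big(N(v,\theta w),N(\theta w,v)\big)=\frac1Z\sum_\tau\Big\|\sum_{\omega\in\Omega_\tau}W_\tau(\omega)\sum_vb_v\Psi(\omega,v)\Big\|^2\ge0.\qedhere
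\]
\end{proof}

Far from the origin, $M$ moves a function on $\{0,1,2,\dots\}$ like a random walk with a drift towards the origin, where mass is lost. A wide bump is therefore hardly changed by a few steps, yet is destroyed after a number of steps proportional to its width. This is where $n>2$ is essential.

\begin{lemma}\label{lem:bump}
There is a constant $A=A(n)$ with the following property. For all integers $B\ge1$ and $K\ge2B$, there is a unit vector $\xi$ such that
\begin{align}
1-\kappa_\xi(i,j)&\le\frac{\pi^2B^2}{K^2}+Bs^K&&\text{if }i+j\le B,\label{eq:slow}\\
\kappa_\xi(i,j)&\le\frac12&&\text{if }i\ge AK.\label{eq:drop}
\end{align}
\end{lemma}

\begin{proof}
Let $\xi(k):=\sqrt{2/K}\,\sin(\pi(k-K)/K)$ for $K\le k\le2K$, and $\xi(k):=0$ otherwise. Then $\|\xi\|=1$.

Let $R$ be the shift $\delta_k\mapsto\delta_{k-1}$ on $\ell^2(\Z)$, so that $\|\xi-R\xi\|\le\sqrt2\pi/K$. On vectors supported in $[K-B,\infty)$, the operators $\alpha$ and $\alpha^*$ differ from $R$ and $R^{-1}$ by at most $s^{2(K-B)}\le s^K$ in norm. Let $i+j\le B$. Replacing the factors of $(M^*)^jM^i$ one at a time shows that $\kappa_\xi(i,j)$ is within $Bs^K$ of a convex combination of the numbers $\langle\xi,R^l\xi\rangle$ with $|l|\le B$. As
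\[
1-\langle\xi,R^l\xi\rangle=\tfrac12\|\xi-R^l\xi\|^2\le\frac{\pi^2l^2}{K^2},
\]
this proves~\eqref{eq:slow}.

Next let $Q\delta_k:=s^{-k}\delta_k$. On finitely supported vectors, $QMQ^{-1}=(\alpha+\alpha^*)/n$, which has norm at most $2/n$. Since $\|Q^{-1}\|\le1$ and $\|Q\xi\|\le s^{-2K}$,
\[
\kappa_\xi(i,j)\le\|M^i\xi\|\le s^{-2K}(2/n)^i.
\]
This proves~\eqref{eq:drop} with $A:=\log(2s^{-2})/\log(n/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Rescale $\Gamma$ to have unit spacing, and take $B\ge1$ to be an integer. Let $K\ge2B$ and take $\xi$ from Lemma~\ref{lem:bump}. Under the limiting distribution, put
\[
G(v):=\E\,\kappa_\xi\big(N(0,v),N(v,0)\big).
\]
By hypothesis (1), $G(w-v)$ is the limit of the expectations of $\kappa_\xi(N(v,w),N(w,v))$. A model which factorizes across a mirror is invariant under the reflection in it. Together with Lemma~\ref{lem:RP}, this shows that $G$ is reflection positive. Also $G(0)=1$.

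By hypothesis (2) and~\eqref{eq:slow}, $G(0)-G(e)\le C/K^2$ for nearest neighbors $e$. Hence~\eqref{eq:drop} and Lemma~\ref{lem:IR} give
\[
\tfrac12\,\P(N(0,v)\ge AK)\le1-G(v)\le\frac{C\log|v|}{K^2}.
\]
This is the stated bound for $t\ge2AB$. For smaller $t$ the bound holds after increasing $C$. Integrating over $t$ gives the bound on the expectation.
\end{proof}

\section{Homomorphisms into trees}\label{sec:trees}

In this section we prove Theorem~\ref{thm:tree}. Here the tree itself replaces the string operator. To obtain a translation-invariant measure we add a weak attraction to the root.

Let $\Lambda\subset\Z^2$ be finite, with all vertices of its external boundary even. For $\eps\ge0$, let $\mu_{\Lambda,\eps}$ be the measure on homomorphisms $f$ to $T_\Delta$ which equal $o$ on that boundary, with weight $\exp(-\eps\sum_{v\in\Lambda}|f(v)|)$. We call $|f|$ the \emph{depth}.

Given the depth, $f$ is obtained by independent uniform choices. For each $k\ge1$, each connected component of $\{|f|\ge k\}$ chooses its ancestor at depth $k$ among the children of its ancestor at depth $k-1$. There are $\Delta$ options when $k=1$ and $\Delta-1$ options otherwise.

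\begin{lemma}\label{lem:treeFKG}
Under $\mu_{\Lambda,\eps}$ the depth is positively associated, and it is stochastically increasing in $\Lambda$. If $\mathcal C$ is the component of a given vertex in $\{|f|\ge2\}$, then
\begin{equation}\label{eq:cluster}
\mu_{\Lambda,\eps}(|\mathcal C|\ge m)\le\Delta^2e^{-2\eps m}\qquad\text{for }m\ge1.
\end{equation}
\end{lemma}

\begin{proof}
For the FKG lattice condition it suffices to show that the number of components of $\{|f|\ge k\}$ is a supermodular function of the depth. A vertex of this set whose parity differs from that of $k$ has depth at least $k+1$, so its four neighbors also belong to the set. Regard each such vertex as a hyperedge joining its neighbors. The number of components is then the number of vertices in the set with the parity of $k$, minus the graphic rank of the set of hyperedges. The first term is modular and the rank is submodular, as required. Monotonicity in $\Lambda$ follows by conditioning on the decreasing event that the depth vanishes on the boundary of the smaller domain.

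On $\mathcal C$ the values of $f$ have a common ancestor $a$ at depth $2$. On the external boundary of $\mathcal C$, the function $f$ equals the parent $b$ of $a$. Fix an automorphism of the tree which fixes $b$ and exchanges $a$ and $o$, and apply it to the values on $\mathcal C$. The result is a homomorphism whose depth is lower by $2$ throughout $\mathcal C$, so its weight is larger by the factor $e^{2\eps|\mathcal C|}$. For given $a$ this map is injective, since $\mathcal C$ is recovered as a component of $\{f\neq b\}$. Summing over $a$ proves~\eqref{eq:cluster}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We may assume that $L$ is large. Put $\eps:=L^{-3}$. By Lemma~\ref{lem:treeFKG}, the depth under $\mu_{\Lambda,\eps}$ is tight and increases to a limit as $\Lambda\uparrow\Z^2$. The limit does not depend on the sequence of domains. It is therefore invariant under translations by the even sublattice $\Gamma$ and under its mirrors. Let $\mu_\eps$ be the law of the homomorphism obtained from the limiting depth by the uniform choices above.

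In a monotone coupling, the depths at two vertices $v,w$ eventually stabilize. So does the largest $k$ for which they are connected in $\{|f|\ge k\}$. These data determine the conditional law of $(f(v),f(w))$, so the law of this pair converges.

Let $F\colon T_\Delta\to\ell^2(T_\Delta)$ satisfy $\|F\|\le1$, with $F(a)$ supported on the ancestors of $a$ (including $a$) of depth at least $2$. Then
\[
G(v):=\E_{\mu_\eps}\langle F(f(0)),F(f(v))\rangle
\]
is reflection positive on $\Gamma$. Indeed, in a symmetric domain the two sides of a mirror are, given the values on the mirror, independent and identically distributed up to reflection.

Take $v:=(L^4,L^4)$. By~\eqref{eq:cluster}, $0$ and $v$ are connected in $\{|f|\ge2\}$ with probability at most $\Delta^2e^{-L}$. If they are not connected, then given the depth, with probability at least $1-\frac1{\Delta-1}\ge\frac12$ the values $f(0)$ and $f(v)$ have no common ancestor at depth $2$. Their images under $F$ are then orthogonal. Lemma~\ref{lem:IR} thus gives, with $e:=(1,1)$,
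\begin{equation}\label{eq:treeIR}
\E_{\mu_\eps}\|F(f(0))\|^2\le C\log L\cdot\E_{\mu_\eps}\|F(f(0))-F(f(e))\|^2+\Delta^2e^{-L}.
\end{equation}

We make two choices of $F$. Let $a^{(k)}$ denote the $k$th ancestor of $a$. For $K\ge2$, first take
\[
F(a):=\sqrt{2/K}\sum_{0\le k\le\min(K,|a|-2)}\sin(\pi k/K)\,\delta_{a^{(k)}}.
\]
The images of adjacent vertices are at distance at most $\sqrt2\pi/K$, and $\|F(a)\|=1$ when $|a|\ge K+2$. So~\eqref{eq:treeIR} gives
\begin{equation}\label{eq:treetail}
\mu_\eps(|f(0)|\ge K+2)\le\frac{C\log L}{K^2}+\Delta^2e^{-L}.
\end{equation}
Second, let $F(a)$ be the unit vector at the ancestor of $a$ of depth $2$, and $F(a):=0$ if $|a|<2$. Then $F(f(0))=F(f(e))$ unless $|f(0)|\le2$. So~\eqref{eq:treeIR} gives
\begin{equation}\label{eq:treereturn}
\mu_\eps(|f(0)|\le2)\ge\frac c{\log L}.
\end{equation}

Finally, let $\Lambda:=\{\|v\|_1\le L\}$. On $\Lambda$ the depth is at most $L+1$, so $\eps\sum_\Lambda|f|\le C$. Hence the law of $f_L$ has a density with respect to $\mu_{\Lambda,\eps}$ which is bounded above and below by constants. Moreover, the depth under $\mu_{\Lambda,\eps}$ is dominated by the depth under $\mu_\eps$. Thus~\eqref{eq:treetail} and~\eqref{eq:treereturn} hold for $f_L$, up to constant factors. The latter is the second claim of the theorem. Summing the former over $K\le L$ gives the first.
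\end{proof}

\section{Discussion and open questions}

\begin{enumerate}
\item Does the loop $O(n)$ model have exponential decay for all $n>2$ and $x>0$? Two ingredients are missing when $x>1/\sqrt n$. One is a periodic limit to which Theorem~\ref{thm:general} applies. The other is a criterion which turns rarity of loops at one scale into exponential decay. In Section~\ref{sec:nocrit} both are supplied by theorems that rely on positive association.

\item Is $\E|f_L(0)|$ bounded for $\Delta\ge3$? In view of Lemma~\ref{lem:treeFKG} we expect a dichotomy like that of~\cite{DHLRR}, and Theorem~\ref{thm:tree} would exclude its delocalized alternative.

\item Theorem~\ref{thm:general} allows triangular symmetry. So the proof of Theorem~\ref{thm:potts} also excludes uniform crossing estimates for $q>4$ on lattices such as the kagome lattice. Discontinuity follows there from the corresponding version of the theorem of~\cite{DT}. Lattices without mirror symmetry seem to require a new idea.

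\item Our argument uses the positive speed of random walk on the target, so it says nothing about homomorphisms into $\Z^m$. The question of~\cite{CPST} about these targets is not addressed here.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ADC} M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194, 2021.
\bibitem{Bax} R. J. Baxter. Potts model at the critical temperature. \emph{J. Phys. C} 6, 1973.
\bibitem{BKW} R. J. Baxter, S. B. Kelland and F. Y. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. \emph{J. Phys. A} 9, 1976.
\bibitem{BF} D. Bernard and G. Felder. Quantum group symmetries in two-dimensional lattice quantum field theory. \emph{Nuclear Phys. B} 365, 1991.
\bibitem{Bou} J. Bourgain. The metrical interpretation of superreflexivity in Banach spaces. \emph{Israel J. Math.} 56, 1986.
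\bibitem{CPST} N. Chandgotia, R. Peled, S. Sheffield and M. Tassy. Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$. \emph{Comm. Math. Phys.} 387, 2021.
\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.
\bibitem{DGPS} H. Duminil-Copin, A. Glazman, R. Peled and Y. Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. \emph{J. Eur. Math. Soc.} 23, 2021.
\bibitem{DHLRR} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi and G. Ray. Logarithmic variance for the height function of square-ice. \emph{Comm. Math. Phys.} 396, 2022.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268, 2026.
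\bibitem{DLM} H. Duminil-Copin, J.-H. Li and I. Manolescu. Universality for the random-cluster model on isoradial graphs. \emph{Electron. J. Probab.} 23, 2018.
\bibitem{DPSS} H. Duminil-Copin, R. Peled, W. Samotij and Y. Spinka. Exponential decay of loop lengths in the loop $O(n)$ model with large $n$. \emph{Comm. Math. Phys.} 349, 2017.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.
\bibitem{DT} H. Duminil-Copin and V. Tassion. Renormalization of crossing probabilities in the planar random-cluster model. \emph{Mosc. Math. J.} 20, 2020.
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
\bibitem{GL} A. Glazman and P. Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406, 2025.
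\bibitem{GM} A. Glazman and I. Manolescu. Exponential decay in the loop $O(n)$ model on the hexagonal lattice for $n>1$ and $x<\frac1{\sqrt3}+\eps(n)$. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.
\bibitem{KS} R. Koteck\'y and S. B. Shlosman. First-order phase transitions in large entropy lattice models. \emph{Comm. Math. Phys.} 83, 1982.
\bibitem{LMMRS} L. Laanait, A. Messager, S. Miracle-Sol\'e, J. Ruiz and S. Shlosman. Interfaces in the Potts model I. \emph{Comm. Math. Phys.} 140, 1991.
\bibitem{MT} G. Menz and M. Tassy. A variational principle for a non-integrable model. \emph{Probab. Theory Related Fields} 177, 2020.
\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield. Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces. \emph{Duke Math. J.} 134, 2006.
\bibitem{Nie} B. Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.} 49, 1982.
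\bibitem{OAI} OpenAI. The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$. Preprint, github.com/openai/math, 2026.
\bibitem{PS} R. Peled and Y. Spinka. Lectures on the spin and loop $O(n)$ models. In \emph{Sojourns in Probability Theory and Statistical Physics I}, Springer, 2019.
\bibitem{RS} G. Ray and Y. Spinka. A short proof of the discontinuity of phase transition in the planar random-cluster model with $q>4$. \emph{Comm. Math. Phys.} 378, 2020.
\bibitem{Tag} L. Taggi. Shifted critical threshold in the loop $O(n)$ model at arbitrarily small $n$. \emph{Electron. Commun. Probab.} 23, 2018.
\bibitem{TL} H. N. V. Temperley and E. H. Lieb. Relations between the `percolation' and `colouring' problem and other graph-theoretical problems associated with regular planar lattices. \emph{Proc. Roy. Soc. London A} 322, 1971.
\bibitem{Wor} S. L. Woronowicz. Twisted $SU(2)$ group. An example of a non-commutative differential calculus. \emph{Publ. Res. Inst. Math. Sci.} 23, 1987.
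\end{thebibliography}
\end{document}
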